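\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{The Onsager exponent of the inviscid primitive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

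\begin{document}
\maketitle

\begin{abstract}
We determine the regularity threshold for conservation of energy in the three-dimensional inviscid primitive equations, with the vertical velocity understood as the distribution given by incompressibility. All weak solutions with horizontal velocity in $C^\alpha$ conserve energy if and only if $\alpha>1/2$. The threshold involves only the horizontal variables, and we also find the sharp summability index on the Besov scale. The same exponent governs the vanishing viscosity limit: with rotation and without forcing, smooth solutions can dissipate anomalously while staying bounded in $C^{1/2}$, but in no smaller H\"older space. If the vertical velocity is an integrable function, we show that energy is conserved already for $\alpha>(3-\sqrt5)/2$.
\end{abstract}

\section{Introduction}

The primitive equations are the standard model for large scale flows in the ocean and the atmosphere. We study them in the periodic channel $U=\T^2\times(0,\pi)$, where $\T=\R/2\pi\Z$, and we write $Q=(0,T)\times U$. The horizontal variable is $x=(x_1,x_2)$ and the vertical one is $z$. The operators $\nabla$ and $\diver$ act in $x$ only. At constant temperature the inviscid equations are
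\begin{subequations}\label{eq:pe}
\begin{gather}
\partial_t u+\diver(u\otimes u)+\partial_z(wu)+\Omega u^\perp+\nabla p=0,\label{eq:mom}\\
\partial_z p=0,\\
\diver u+\partial_z w=0,\qquad w|_{z=0}=w|_{z=\pi}=0.\label{eq:inc}
\end{gather}
\end{subequations}
Here $u=(u_1,u_2)$ is the horizontal velocity, $u^\perp=(-u_2,u_1)$, $w$ is the vertical velocity, $p$ is the pressure and $\Omega\in\R$ is the Coriolis parameter. We put $\overline f=\frac1\pi\int_0^\pi f\de z$ and $\widetilde f=f-\overline f$. Then \eqref{eq:inc} is equivalent to
\begin{equation}\label{eq:w}
\diver\overline u=0,\qquad w=w[u]:=-\int_0^z\diver u\de z'.
\end{equation}
Thus $u$ is the only independent unknown, and $w$ has one horizontal derivative less than $u$. Smooth solutions conserve the energy
\[
E(t)=\frac12\int_U|u(t)|^2\de x\de z .
\]

We first review what is known. The viscous system has global weak solutions \cite{LTW} and global strong solutions \cite{CT}. The inviscid system is ill-posed in Sobolev spaces \cite{Ren}, and its smooth solutions may blow up \cite{CINT}. Nevertheless, Chiodaroli and Mich\'alek \cite{CM} used the method of De Lellis and Sz\'ekelyhidi \cite{DS} to construct infinitely many global bounded weak solutions, which need not conserve energy. Bounded solutions that are admissible for the energy $E$ were obtained in \cite{BMT3}.

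These results raise Onsager's question \cite{Ons}: how regular can a non-conservative solution be? For the Euler equations the critical H\"older exponent is $1/3$, see \cite{CET,Ise}. For \eqref{eq:pe} the question was posed by Boutros, Markfelder and Titi \cite{BMT1}. Among other criteria, they proved conservation of energy in the following cases:
\begin{itemize}
\item $u\in L^3(0,T;B^\alpha_{3,\infty})$ with $\alpha>2/3$, with no assumption on $w$;
\item $u\in L^4(0,T;B^\alpha_{4,\infty})$ with $\alpha>1/2$, and $w\in L^2(Q)$.
\end{itemize}
The second criterion led them to suggest that the Onsager exponent of \eqref{eq:pe} is $1/2$. Bounded domains and the vanishing viscosity limit were treated in \cite{NTWZ}. In \cite{BMT2}, Boutros, Markfelder and Titi introduced generalised weak solutions, for which $wu$ is defined by convolution of Fourier coefficients, and they constructed non-conservative ones. Those solutions are not known to have bounded energy, and the sharpness of the criteria was left open.

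In this paper we find the threshold. With no assumption on $w$, we lower the exponent $2/3$ to $1/2$, and we construct non-conservative solutions of class $C^{1/2}$ from all smooth initial data. We then show that $1/2$ is also the exact threshold for anomalous dissipation in the viscous rotating system. This second statement concerns only smooth solutions, so it does not depend on any notion of weak solution. Finally, we show that $1/2$ is \emph{not} the threshold in the class $w\in L^2(Q)$ for which it was first suggested.

The exponent has a simple origin. A wave of amplitude $a$, horizontal frequency $\lambda$ and vertical frequency of order one has vertical velocity of size $\lambda a$. It carries a vertical momentum flux $wu$ of size $\lambda a^2$, and this is of order one when $a=\lambda^{-1/2}$.

The article is organized as follows. Section \ref{sec:main} contains the definitions and the main results. Section \ref{sec:cons} proves all the conservation statements from one flux estimate. In Sections \ref{sec:exist} and \ref{sec:osc} we construct the non-conservative weak solutions. Section \ref{sec:anom} is devoted to anomalous dissipation. Two auxiliary lemmas are collected in Section \ref{sec:app}.

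\section{The main results}\label{sec:main}

We extend $u$ evenly and $w$ oddly to $2\pi$-periodic functions of $z$. We write $\|\cdot\|_p$ for the norm of $L^p(Q)$. The horizontal and vertical moduli of continuity are
\[
\omega_p(f,h)=\sup_{|x'|\le h}\|f(t,x+x',z)-f\|_p,\qquad
\varpi_p(f,h)=\sup_{|\zeta|\le h}\|f(t,x,z+\zeta)-f\|_p .
\]
The horizontal Besov space $\mathcal B^{1/2}_{p,q}$ is given by the norm
\[
\|f\|_p+\big\|\big(2^{j/2}\omega_p(f,2^{-j})\big)_{j\ge0}\big\|_{\ell^q}.
\]
It requires no regularity in $t$ or $z$.

We denote by $\hat f(k)$, $k\in\Z^2$, the Fourier coefficients of $f$ in $x$. They are functions of $(t,z)$. Fix an even $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and let $S_\lambda$ be the multiplier $\chi(|k|/\lambda)$. In Sections \ref{sec:main}--\ref{sec:osc} the frequencies $\lambda,\Lambda,\mu$ range over $1,2,4,\dots$

\subsection{The inviscid equations}

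\begin{dfn}\label{dfn:weak}
A function $u\in C([0,T];L^2_w(U;\R^2))$ with $\diver\overline u=0$ is a \emph{weak solution} of \eqref{eq:pe} if, with $w=w[u]$,
\begin{equation}\label{eq:weak}
\int_Q\big(u\cdot\partial_t\phi+u\otimes u:\nabla\phi-\Omega u^\perp\cdot\phi\big)
+\lim_{\Lambda\to\infty}\int_Q(S_\Lambda w)(S_\Lambda u)\cdot\partial_z\phi=0
\end{equation}
for all $\phi\in C_c^\infty((0,T)\times\overline U;\R^2)$ with $\diver\overline\phi=0$.
\end{dfn}

If $w\in L^2(Q)$, this is the usual definition. If $u\in\mathcal B^{1/2}_{3,2}$, the limit exists by the duality of $H^{1/2}(\T^2)$ and $H^{-1/2}(\T^2)$. For the solutions that we construct, the product exists in a stronger sense than \eqref{eq:weak} asks for. With $\langle k\rangle=1+|k|$, set
\begin{equation}\label{eq:norms}
\|f\|_*=\sum_k\frac{\|\hat f(k)\|_{L^1_{t,z}}}{\langle k\rangle},\qquad
[f,g]=\sum_{k,l}\frac{\|\hat f(k)\hat g(l)\|_{L^1_{t,z}}}{\langle k+l\rangle}.
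\end{equation}
If $[w,u]<\infty$, the convolution of Fourier coefficients that defines $wu$, as in \cite{BMT2}, converges absolutely, and $\|wu\|_*\le[w,u]$. By dominated convergence, $(S_\Lambda w)(S_\Lambda u)\to wu$ in $\|\cdot\|_*$, and every other horizontal mollification of the two factors has the same limit.

\begin{thm}\label{thm:cons}
Every weak solution $u\in\mathcal B^{1/2}_{3,2}$ satisfies $E(t)=E(0)$ for all $t\in[0,T]$. In particular, this holds if $u\in L^3(0,T;B^\alpha_{3,\infty})$ with $\alpha>1/2$.
\end{thm}

\begin{thm}\label{thm:flex}
Let $T>0$, $\Omega\in\R$ and $u_0\in C^\infty(\overline U;\R^2)$ with $\diver\overline{u_0}=0$. There are infinitely many weak solutions with $u(0)=u_0$ such that
\begin{itemize}
\item $u\in C^{1/2}(\overline Q)$ and $u\in\mathcal B^{1/2}_{\infty,q}$ for every $q>2$;
\item all derivatives of $u$ in $t$ and $z$ are continuous on $\overline Q$;
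\item $[w,u]<\infty$;
\item $E$ is smooth and not constant, and $E'<0$ on $[0,T]$ if $\partial_zu_0\not\equiv0$.
\end{itemize}
\end{thm}

\begin{cor}
Let $0<\alpha<1$. All weak solutions in $L^\infty(0,T;C^\alpha(\overline U))$ conserve energy if and only if $\alpha>1/2$.
\end{cor}

The situation changes if $w$ is assumed to be a function.

\begin{thm}\label{thm:golden}
Let $3\le q\le\infty$, $\frac2q+\frac1r=1$ and $0\le\beta\le\alpha<\frac12$. Let $u\in L^q(Q)$ be a weak solution with $w\in L^r(Q)$ and
\[
\omega_q(u,h)+\varpi_q(u,h)\le Ch^\alpha,\qquad \omega_r(w,h)\le Ch^\beta .
\]
If $\alpha(3+\beta-\alpha)>1$, then $E$ is constant. In particular, for
\[
\alpha>\tfrac{3-\sqrt5}{2}=0.381\ldots
\]
the energy is conserved if $u\in L^4(0,T;B^\alpha_{4,\infty})$ and $w\in L^2(Q)$, and also if $u\in L^\infty(0,T;C^\alpha)$ and $w\in L^1(Q)$.
\end{thm}

\begin{rem}
The corresponding condition in \cite{BMT1} is $2\alpha+\beta>1$. Both conditions reduce to $\alpha>1/3$ for $\beta=\alpha$, and ours is weaker for $\beta<\alpha$. Theorem \ref{thm:golden} shows that $w$ cannot be integrable in Theorem \ref{thm:flex}, so a generalised product is unavoidable there. We do not know whether the number $(3-\sqrt5)/2$ is optimal.
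\end{rem}

\subsection{The vanishing viscosity limit}

For $\nu>0$ we replace \eqref{eq:mom} by
\begin{equation}\label{eq:visc}
\partial_t u+\diver(u\otimes u)+\partial_z(wu)+\Omega u^\perp+\nabla p=\nu(\Delta_x+\partial_z^2)u,\qquad \partial_zu|_{z=0,\pi}=0 .
\end{equation}
If $\diver\overline{u_0}=0$ and the even extension of $u_0$ is smooth, this problem has a unique global solution whose even extension is smooth \cite{CT,Pet}. For such a solution $u^\nu$ we denote the dissipated energy by
\[
D^\nu(t)=\nu\int_0^t\!\!\int_U\big(|\nabla u^\nu|^2+|\partial_zu^\nu|^2\big)=E(0)-E(t).
\]

\begin{thm}\label{thm:visc}
\begin{enumerate}
\item[(i)] If smooth solutions $u^\nu$ are bounded in $L^\infty(0,T;C^\alpha(\overline U))$ for some $\alpha>1/2$, then $D^\nu(T)\to0$ as $\nu\to0$.
\item[(ii)] Let $\Omega\ne0$. There are $T,c_0>0$, a smooth shear flow $u_*=u_*(z)$ and, for all small $\nu$, smooth solutions $u^\nu$ such that
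\[
\liminf_{\nu\to0}D^\nu(t)\ge c_0t\qquad\text{for all }t\in[0,T].
\]
They can be chosen to have either one of the following properties:
\begin{enumerate}
\item[(a)] $u^\nu$ is bounded in $L^\infty(0,T;C^{1/2})$, and $u^\nu(0)\to u_*$ in $C^\alpha$ for all $\alpha<1/2$;
\item[(b)] $u^\nu$ is bounded in $L^\infty(0,T;C^\alpha)$ for all $\alpha<1/2$, and $u^\nu(0)\to u_*$ in $C^\infty$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{rem}
For the Navier--Stokes equations, a uniform bound in $C^\alpha$ with $\alpha>1/3$ excludes anomalous dissipation, by the argument of \cite{CET}. Examples just below that exponent, driven by $\nu$-dependent forces, are given in \cite{BCCDS}. There is no force in Theorem \ref{thm:visc}, but our proof of (ii) needs $\Omega\neq0$. Theorems \ref{thm:flex} and \ref{thm:visc}(ii) are independent: we do not claim that the weak solutions of the former are viscous limits.
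\end{rem}

\begin{rem}
The system in \cite{CM} also contains a diffusing temperature $\theta$, with $\partial_zp=-\theta$. Our examples correspond to $\theta=0$. The proofs of Theorems \ref{thm:cons} and \ref{thm:golden} allow a force $f\in L^1(0,T;L^2(U))$, such as the buoyancy force $\nabla\int_0^z\theta\de z'$. It adds the term $\int S_\lambda f\cdot K_\delta v$ to \eqref{eq:dE} below, and this term converges to the work of $f$.
\end{rem}

\section{Conservation of energy}\label{sec:cons}

We filter the two directions at different scales. In $x$ we use the commutator of Constantin, E and Titi \cite{CET}. In $z$ we use a symmetrization in the spirit of Duchon and Robert \cite{DR}. The gain comes from a Littlewood--Paley decomposition in $x$ of the symmetrized flux; compare \cite{CCFS}.

Put $\Delta_1=S_1$ and $\Delta_\mu=S_\mu-S_{\mu/2}$ for $\mu\geq2$. The operator $S_\lambda$ is the convolution with a Schwartz kernel $\rho_\lambda$ of integral one, and $\omega_p(f,Nh)\le(N+1)\omega_p(f,h)$. Hence
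\begin{equation}\label{eq:basic}
\|f-S_\lambda f\|_p+\lambda^{-1}\|\nabla S_\lambda f\|_p+\lambda^{-1}\|\nabla\Delta_\lambda f\|_p\lesssim\omega_p(f,1/\lambda).
\end{equation}
With $\delta_yf=f(\cdot-y)-f$ we have the identity
\[
S_\lambda(fg)-S_\lambda f\,S_\lambda g=\int\rho_\lambda(y)\,\delta_yf\,\delta_yg\de y-(f-S_\lambda f)(g-S_\lambda g).
\]
Therefore
\begin{equation}\label{eq:cet}
\|S_\lambda(fg)-S_\lambda f\,S_\lambda g\|_s\lesssim\omega_r(f,1/\lambda)\,\omega_q(g,1/\lambda),\qquad \tfrac1s=\tfrac1r+\tfrac1q .
\end{equation}

Let $K_\delta$ be the multiplier $\chi(\delta n)$, where $n$ is the vertical frequency. It is the convolution in $z$ with $\kappa_\delta(\zeta)=\delta^{-1}\kappa(\zeta/\delta)$ for an even Schwartz function $\kappa$. We set
\[
v=S_\lambda u,\qquad w_\lambda=S_\lambda w,\qquad E_{\lambda,\delta}=\frac12\int_Uv\cdot K_\delta v,\qquad \omega(h)=\omega_3(u,h).
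\]
For every $t$ we have $E_{\lambda,\delta}(t)\to E(t)$ as $\lambda\to\infty$ and $\delta\to0$. In all cases below, the sequence $S_\lambda(S_\Lambda w\,S_\Lambda u)$ has a weak limit point in $L^1(Q)$ as $\Lambda\to\infty$. We denote it by $S_\lambda(wu)$ and put
\[
\sigma_\lambda=S_\lambda(wu)-w_\lambda v,\qquad \tau_\lambda=S_\lambda(u\otimes u)-v\otimes v .
\]

\begin{lem}\label{lem:flux}
Let $u\in L^3(Q)$ be a weak solution for which this limit point exists, in which case we put $\nu=0$, or a smooth solution of \eqref{eq:visc}. Then for all $t\in[0,T]$
\begin{align*}
|E_{\lambda,\delta}(t)-E_{\lambda,\delta}(0)|\lesssim{}&\varpi_3(u,\delta)\sum_{\mu\le2\lambda}\mu\,\omega(1/\mu)^2+\lambda\,\omega(1/\lambda)^3\\
&+\|\sigma_\lambda\cdot\partial_zK_\delta v\|_1+\nu(\lambda^2+\delta^{-2})\|u\|_2^2 .
\end{align*}
\end{lem}

\begin{proof}
The quantity $E_{\lambda,\delta}$ is a quadratic form in finitely many Fourier coefficients of $u$, and by \eqref{eq:weak} these are absolutely continuous in time. We may therefore test the equation with $S_\lambda K_\delta v$. The Coriolis term vanishes because $K_\delta$ is symmetric. The viscous term is bounded by the last term in the claim. The remaining contribution to $E_{\lambda,\delta}'$ is
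\begin{equation}\label{eq:dE}
\tfrac12\Pi+\int_U\big(\tau_\lambda:\nabla K_\delta v+\sigma_\lambda\cdot\partial_zK_\delta v\big),\qquad
\Pi=\int_{\T^3}\big(v\otimes v:\nabla K_\delta v+w_\lambda v\cdot\partial_zK_\delta v\big).
\end{equation}
By \eqref{eq:basic} and \eqref{eq:cet}, $\|\tau_\lambda:\nabla K_\delta v\|_1\lesssim\lambda\,\omega(1/\lambda)^3$.

It remains to bound $\Pi$. For $\zeta\in\R$ and $z'=z+\zeta$, put
\[
d=v(z')-v(z),\qquad m=\tfrac12\big(v(z')+v(z)\big),\qquad m^\sharp=\int_0^1v(z+s\zeta)\de s .
\]
We claim that
\begin{equation}\label{eq:sym}
\Pi=\frac14\int_\R\int_{\T^3}\Big(\kappa_\delta(\zeta)\big(2\,d\otimes d:\nabla m+|d|^2\diver m\big)+\zeta\kappa_\delta'(\zeta)\,|d|^2\diver m^\sharp\Big)\de x\de z\de\zeta .
\end{equation}
On fields with bounded horizontal frequencies, both sides are continuous in $L^3(\T^3)$. So we may assume that $v$ is smooth. Let $N=-v\cdot\nabla v-w_\lambda\partial_zv$. Then $\int N\cdot v=0$ and $\int N\cdot K_\delta v=\Pi$, which gives
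\[
-2\Pi=\int_\R\int_{\T^3}\kappa_\delta(\zeta)\,\big(N(z')-N(z)\big)\cdot d .
\]
Moreover,
\[
\big(N(z')-N(z)\big)\cdot d=-d\otimes d:\nabla m-\big(m\cdot\nabla+w_\lambda(z')\partial_{z'}+w_\lambda(z)\partial_z\big)\frac{|d|^2}2 ,
\]
where $z$ and $z'$ are treated as independent variables. We integrate by parts in $x$, $z$ and $z'$. Since $\partial_zw_\lambda=-\diver v$ and $w_\lambda(z')-w_\lambda(z)=-\zeta\diver m^\sharp$, we obtain \eqref{eq:sym}.

Each term of \eqref{eq:sym} pairs $\nabla b$, where $b$ is $m$ or $m^\sharp$, with a quadratic expression $P$ in $d$. We have $\omega_3(b,h)\lesssim\omega(h)$ and $\omega_{3/2}(P,h)\lesssim\|d\|_3\,\omega(h)$. Since $S_{\mu/4}\nabla\Delta_\mu b=0$, estimate \eqref{eq:basic} yields
\[
\int_0^T\Big|\int_{\T^3}\nabla b:P\Big|\de t\lesssim\sum_{\mu\le2\lambda}\|\nabla\Delta_\mu b\|_3\,\|P-S_{\mu/4}P\|_{3/2}\lesssim\|d\|_3\sum_{\mu\le2\lambda}\mu\,\omega(1/\mu)^2 .
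\]
Finally, $\|d\|_3\lesssim(1+|\zeta|/\delta)\,\varpi_3(u,\delta)$. Integration in $\zeta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cons}]
The hypothesis says that $u\in L^3(Q)$ and $\sum_\mu\mu\,\omega(1/\mu)^2<\infty$. For $\Lambda\ge2\lambda$ let $f=S_\Lambda w$ and $g=S_\Lambda u$. Split $f=f_0+\sum_{\mu\ge16\lambda}\Delta_\mu f$ with $f_0=S_{8\lambda}f$. By inspection of the Fourier supports,
\[
S_\lambda(fg)-w_\lambda v=\big(S_\lambda(f_0g)-S_\lambda f_0\,S_\lambda g\big)+\sum_{\mu\ge16\lambda}S_\lambda\big(\Delta_\mu f\,(g-S_{\mu/8}g)\big).
\]
By \eqref{eq:w} and \eqref{eq:basic}, $\|f_0\|_3\lesssim\lambda\,\omega(1/\lambda)$ and $\|\Delta_\mu f\|_3\lesssim\mu\,\omega(1/\mu)$. Together with \eqref{eq:cet}, this bounds the right-hand side in $L^{3/2}(Q)$ uniformly in $\Lambda$. So the limit point exists, and
\begin{equation}\label{eq:sigma}
\|\sigma_\lambda\|_{3/2}\lesssim\sum_{\mu\ge\lambda}\mu\,\omega(1/\mu)^2\to0\qquad\text{as }\lambda\to\infty.
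\end{equation}
Also $\|\partial_zK_\delta v\|_3\lesssim\delta^{-1}\|u\|_3$ and $\lambda\,\omega(1/\lambda)^3\to0$. In Lemma \ref{lem:flux} we let first $\lambda\to\infty$ and then $\delta\to0$. Since $\varpi_3(u,\delta)\to0$ for every $u\in L^3(Q)$, we get $E(t)=E(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:golden}]
Here $S_\Lambda w\,S_\Lambda u\to wu$ in $L^1(Q)$. By \eqref{eq:cet}, $\|\sigma_\lambda\|_{q'}\lesssim\lambda^{-\alpha-\beta}$, where $q'$ is conjugate to $q$. Also $\|\partial_zK_\delta v\|_q\lesssim\delta^{\alpha-1}$. Lemma \ref{lem:flux} gives
\[
|E_{\lambda,\delta}(t)-E_{\lambda,\delta}(0)|\lesssim\delta^\alpha\lambda^{1-2\alpha}+\lambda^{1-3\alpha}+\delta^{\alpha-1}\lambda^{-\alpha-\beta}.
\]
Take $\delta=\lambda^{\alpha-\beta-1}$. The first and third terms then equal $\lambda^{1-\alpha(3+\beta-\alpha)}$. The second is no larger, because $\beta\le\alpha$. It remains to let $\lambda\to\infty$.
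\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:visc}(i)]
We may assume $\alpha<1$. Uniformly in $\nu$ and $t$ we have $|E-E_{\lambda,\delta}|\lesssim\lambda^{-\alpha}+\delta^\alpha$. By Lemma \ref{lem:flux} and \eqref{eq:sigma},
\[
\limsup_{\nu\to0}D^\nu(T)\lesssim\delta^\alpha+\lambda^{-\alpha}+\lambda^{1-3\alpha}+\delta^{-1}\lambda^{1-2\alpha}.
\]
Let $\lambda\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Existence of non-conservative solutions}\label{sec:exist}

The term $\partial_z(wu)$ has zero vertical mean, so it cannot correct an error in the vertically averaged equation. We therefore solve the averaged equation exactly at every step, and relax everything else. Put
\[
\Gamma[u]=\overline{\widetilde u\otimes\widetilde u}.
\]

\begin{dfn}
A field $u\in C^\infty(\overline Q;\R^2)$ is a \emph{subsolution} if $\Gamma[u]$ is positive definite on $(0,T)\times\T^2$ and, for some smooth $p(t,x)$,
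\begin{equation}\label{eq:baro}
\partial_t\overline u+\diver\big(\overline u\otimes\overline u+\Gamma[u]\big)+\Omega\overline u^\perp+\nabla p=0,\qquad\diver\overline u=0 .
\end{equation}
\end{dfn}

The defect of a subsolution is the vector field
\[
R[u]=w[u]\,u+\int_0^z\big(\partial_tu+\diver(u\otimes u)+\Omega u^\perp+\nabla p\big)\de z' .
\]
It vanishes at $z=0$ and, by \eqref{eq:baro}, at $z=\pi$. Hence for $\phi$ as in Definition \ref{dfn:weak},
\begin{equation}\label{eq:defect}
\int_Q\big(u\cdot\partial_t\phi+u\otimes u:\nabla\phi-\Omega u^\perp\cdot\phi+wu\cdot\partial_z\phi\big)=\int_QR[u]\cdot\partial_z\phi .
\end{equation}
Note that $\overline u$ and $\Gamma[u]$ determine $\nabla p$. They also determine the energy, since $E=\frac\pi2\int_{\T^2}(|\overline u|^2+\tr\Gamma[u])\de x$.

\begin{thm}\label{thm:hp}
Every subsolution $u^0$ is a uniform limit of weak solutions $u$ which have the first three properties in Theorem \ref{thm:flex} and satisfy
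\[
u(0)=u^0(0),\qquad\overline u=\overline{u^0},\qquad\Gamma[u]=\Gamma[u^0].
\]
\end{thm}

The proof is an iteration in which the defect tends to zero only in the weak norm $\|\cdot\|_*$. Iterations of this kind go back to Christ \cite{Chr}; for fluid equations see \cite{LR,Gis}. The following lemma provides one step. It is proved in Section \ref{sec:osc}.

\begin{lem}[Oscillatory lemma]\label{lem:osc}
Let $u$ be a subsolution, $i\in\{1,2\}$ and $0<\eta<1$. There is a subsolution $u^+=u+b$ with $b(0)=0$, $\overline b=0$ and $\Gamma[u^+]=\Gamma[u]$ such that
\begin{enumerate}
\item[(i)] $\|b\|_{\mathcal B^{1/2}_{\infty,2+\eta}}\le\eta$, and $\|\partial_t^j\partial_z^lb\|_\infty\le\eta$ for $j+l\le1/\eta$;
\item[(ii)] $\|R_i[u^+]\|_*\le\eta$ and $\|R_{3-i}[u^+]-R_{3-i}[u]\|_*\le\eta$;
\item[(iii)] $\big[w[b],u\big]+\big[w[u],b\big]+\big[w[b],b\big]\le\|R_i[u]\|_*+\eta$.
\end{enumerate}
\end{lem}

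\begin{proof}[Proof of Theorem \ref{thm:hp}]
Fix $\eta\in(0,1)$. We obtain $u^m$ from $u^{m-1}$ by Lemma \ref{lem:osc}, with $2^{-m}\eta$ in place of $\eta$ and with $i$ alternating between $1$ and $2$. Write $w^m=w[u^m]$. By (ii), $\|R[u^m]\|_*\lesssim2^{-m}$ for $m\ge2$.

By (i), the sequence $u^m$ converges uniformly, together with all its derivatives in $(t,z)$. It also converges in $\mathcal B^{1/2}_{\infty,q}$ for every $q>2$. Its limit $u$ therefore has the asserted regularity, and $\|u-u^0\|_\infty\le\eta$. The initial value, the vertical mean and $\Gamma$ are those of $u^0$.

Consider the arrays $\big(\widehat{w^m}(k)\widehat{u^m}(l)\big)_{k,l}$. By (iii), they form a Cauchy sequence for the weighted $\ell^1(L^1_{t,z})$ norm in \eqref{eq:norms}. Each entry converges uniformly to $\hat w(k)\hat u(l)$. It follows that $[w,u]<\infty$ and $\|w^mu^m-wu\|_*\to0$. Since $|\int_Qf\psi|\le C_\psi\|f\|_*$ for smooth $\psi$, we can pass to the limit in \eqref{eq:defect}. This gives \eqref{eq:weak}.
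\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
By Theorem \ref{thm:hp} it suffices to find subsolutions that start from $u_0$, have the required energy, and have pairwise different $\Gamma$.

Let $X$ be a five-dimensional space of smooth real functions of $z$ with mean zero, and let $P_X$ be the $L^2$ projection onto $X$. Consider the smooth map
\[
\mathbb S^1\times\T^2\times\R\times X\to X^2,\qquad(\xi,x,s,f)\mapsto sP_X\big(\xi\cdot\widetilde{u_0}(x,\cdot)\big)\,\xi+f\,\xi^\perp .
\]
Its domain has dimension $9$ and its target has dimension $10$, so it omits some $\varphi\in X^2$. For $t>0$ and any $\xi$ and $x$, the function $\xi\cdot(\widetilde{u_0}(x,\cdot)+t\varphi)$ is then not identically zero. Thus $\Gamma_1=\Gamma[\widetilde{u_0}+t\varphi]$ is positive definite for $t>0$.

For $\theta>0$ set $\widetilde u=e^{-\theta t}(\widetilde{u_0}+t\varphi)$, and let $\overline u$ solve \eqref{eq:baro} with datum $\overline{u_0}$. This is the two-dimensional Euler system with a smooth force; the Coriolis term does not enter the vorticity equation. So $\overline u$ exists and is smooth on $[0,T]$, see \cite{Kato}. All spatial derivatives of the force are bounded uniformly in $\theta$, and hence so is $\nabla\overline u$. The subsolution $\overline u+\widetilde u$ satisfies
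\[
E'(t)=\pi e^{-2\theta t}\int_{\T^2}\Big(\Gamma_1:\nabla\overline u+\tfrac12\partial_t\tr\Gamma_1-\theta\tr\Gamma_1\Big)\de x .
\]
If $\widetilde{u_0}\not\equiv0$, then $\int\tr\Gamma_1\de x$ has a positive minimum on $[0,T]$, and $E'<0$ for all large $\theta$. If $\widetilde{u_0}\equiv0$, then $\Gamma_1$ does not depend on $x$, and $E(t)=E(0)+ct^2e^{-2\theta t}$ with $c>0$. Different values of $\theta$ give different matrices $\Gamma=e^{-2\theta t}\Gamma_1$.
\end{proof}

\section{Proof of Lemma \ref{lem:osc}}\label{sec:osc}

We treat $i=2$ by means of waves that oscillate in $x_1$. For $i=1$ one exchanges the two indices.

A \emph{profile} is a smooth function $F(t,x,z,\vartheta)=\sum_nF_{(n)}(t,x,z)e^{in\vartheta}$ on $\overline Q\times\T$. We write
\[
F^\lambda(t,x,z)=F(t,x,z,\lambda x_1),\qquad \cW F=-\int_0^z\partial_\vartheta F_1\de z',
\]
where $F_1$ is the first component of a vector-valued profile. Let $r=R_2[u]$ and $\Gamma=\Gamma[u]$. Choose $\psi\in C_c^\infty((0,T)\times(0,\pi))$ with $0\le\psi\le1$ and
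\begin{equation}\label{eq:psi}
\|(1-\psi^2)r\|_*\le\eta/4 .
\end{equation}
Let $J\subset(0,T)$ be a compact interval such that $\psi=0$ for $t\notin J$. We will choose three large parameters $N$, $M$ and $\lambda$, in this order.

\medskip\noindent\emph{Step 1: keeping $\overline u$ and $\Gamma$ fixed.}
Let $P$ be an $\R^2$-valued profile that vanishes for $t\notin J$. For small $\sigma$ put $y_\sigma=\widetilde u+\sigma\widetilde P$ and
\[
\Phi_\sigma[P]=\overline u+\Gamma^{1/2}\big(\overline{y_\sigma\otimes y_\sigma}\big)^{-1/2}y_\sigma .
\]
The matrix $\Gamma$ is uniformly positive on $J\times\T^2$, and the formula gives $u$ for $t\in(0,T)\setminus J$. So $\Phi_\sigma[P]$ is a profile and depends smoothly on $\sigma$. For each $\vartheta$ it has the same vertical mean and the same matrix $\Gamma$ as $u$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Phi_\sigma[P]=u+\sigma\cL P+\sigma^2G_\sigma,\qquad\cL P=P-\overline P+\mathcal T\big(\overline{P\otimes\widetilde u}\big)\,\widetilde u .
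\end{equation}
Here the profiles $G_\sigma$ are bounded in every $C^m$ as $\sigma\to0$. The map $\mathcal T$ is linear on $2\times2$ matrices, is smooth in $(t,x)\in(0,T)\times\T^2$, and does not depend on $P$.

\medskip\noindent\emph{Step 2: a single wave.}
Define
\[
A=\Big(\partial_z\big(N^{-2}\psi\cos(\vartheta+Nz)\big),\ -2N^2\psi\,r\sin(\vartheta+Nz)\Big).
\]
Then $\cW A=N^{-2}\psi\sin(\vartheta+Nz)$ and $A_1=O(N^{-1})$, and neither depends on $x$. Therefore
\[
\big\|\big((\cW A)A\big)_{(0)}+\psi^2r\,e_2\big\|_*\lesssim N^{-3},\qquad
\sum_n\big[(\cW A)_{(n)},A_{(-n)}\big]\le\|r\|_*+O(N^{-3}).
\]
Since $\psi$ has compact support in $z$, repeated integration by parts shows that $\overline A$ and $\overline{A\otimes\widetilde u}$ decay faster than any power of $N$, in every $C^m$. The same then holds for $B-A$, where $B=\cL A$. The $C^m$ norms of $A$ grow only polynomially in $N$. We can thus fix $N$ so that
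\begin{equation}\label{eq:res}
\big\|\big((\cW B)B\big)_{(0)}+\psi^2r\,e_2\big\|_*\le\frac\eta4,\qquad
\sum_n\big[(\cW B)_{(n)},B_{(-n)}\big]\le\|r\|_*+\frac\eta2 .
\end{equation}

\medskip\noindent\emph{Step 3: many frequencies.}
To reach the endpoint regularity we distribute the flux over $M$ dyadic frequencies, a device familiar from norm inflation \cite{BP}. Put
\[
P(\vartheta)=M^{-1/2}\sum_{m=1}^M2^{-m/2}A(2^m\vartheta),\qquad F=\cL P .
\]
As $\cL$ is linear and acts pointwise in $\vartheta$,
\[
F(\vartheta)=M^{-1/2}\sum_{m=1}^M2^{-m/2}B(2^m\vartheta),\qquad
\cW F(\vartheta)=M^{-1/2}\sum_{m=1}^M2^{m/2}(\cW B)(2^m\vartheta).
\]
The profile $B$ contains only the harmonics $n=\pm1$. Hence the left-hand sides of \eqref{eq:res} do not change when $B$ is replaced by $F$. Furthermore,
\[
2^{j/2}\omega_\infty\big(\lambda^{-1/2}F^\lambda,2^{-j}\big)\lesssim\|B\|_{C^1}M^{-1/2}\sum_{m=1}^M\min\Big\{\frac{2^j}{2^m\lambda},\frac{2^m\lambda}{2^j}\Big\}^{1/2}.
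\]
By Young's convolution inequality, the $\ell^q$ norm in $j$ of the right-hand side is at most $C\|B\|_{C^1}M^{1/q-1/2}$, uniformly in $\lambda$. We take $q=2+\eta$ and fix $M$ so that the $\ell^q$ norm of the left-hand side is at most $\eta/2$.

\medskip\noindent\emph{Step 4: conclusion.}
Let $\sigma=\lambda^{-1/2}$ and $u^+=\Phi_\sigma[P]^\lambda$. By Step 1, $u^+$ is a subsolution with the same initial value, vertical mean, $\Gamma$ and $p$ as $u$. From now on constants do not depend on $\lambda$. By \eqref{eq:taylor},
\[
b=\sigma F^\lambda+\sigma^2G_\sigma^\lambda,\qquad
w[b]=\sigma^{-1}(\cW F)^\lambda+(\cW G_\sigma)^\lambda+\sigma H_\sigma^\lambda,
\]
with profiles $H_\sigma$ bounded in every $C^m$. The function $b$ and each of its derivatives in $(t,z)$ are $O(\sigma)$. The norm of $\sigma^2G_\sigma^\lambda$ in $\mathcal B^{1/2}_{\infty,q}$ is $O(\sigma)$ as well. Together with Step 3, this gives (i) for large $\lambda$.

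The profiles $\cW F$ and $\cW G_\sigma$ have zero mean in $\vartheta$, and $\sigma^{-1}\lambda^{-1}=\sigma$. Lemma \ref{lem:profile} therefore gives
\begin{gather*}
\big[w[b],u\big]+\big[w[u],b\big]=O(\sigma),\qquad
\big[w[b],b\big]\le\sum_n\big[(\cW F)_{(n)},F_{(-n)}\big]+O(\sigma),\\
\big\|w[u^+]u^+-w[u]u-\big((\cW F)F\big)_{(0)}\big\|_*=O(\sigma).
\end{gather*}
The first line and \eqref{eq:res} give (iii) for large $\lambda$.

Each of $b$, $\partial_tb$ and $u^+\otimes u^+-u\otimes u$ has the form $\sigma Y_\sigma^\lambda$ with profiles $Y_\sigma$ bounded in every $C^m$. By the first estimate of Lemma \ref{lem:profile}, the integral term in $R$ changes by $O(\sigma)$ in $\|\cdot\|_*$; the weight $\langle k\rangle^{-1}$ absorbs the divergence. Hence
\[
\big\|R[u^+]-R[u]+\psi^2r\,e_2\big\|_*\le\eta/4+O(\sigma).
\]
With \eqref{eq:psi} this gives (ii) for large $\lambda$. \qed

\section{Anomalous dissipation}\label{sec:anom}

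This section proves Theorem \ref{thm:visc}(ii). On an unstable shear flow, a wave of horizontal frequency $\lambda$ grows at the rate $\gamma_*\lambda-\nu\lambda^2$. We choose $\lambda\approx\gamma_*/\nu$, so that the wave is neutral. Rotation then makes the shear more unstable, while the momentum flux of the wave makes it less unstable. The two effects balance when the amplitude is of order $\nu^{1/2}$, and such a wave dissipates energy at a rate of order one. This kind of self-tuning to marginal stability is known from formal multiple scales analysis, see Michel and Chini \cite{MC}. We justify it by means of an almost conserved quantity.

\begin{prop}\label{prop:anom}
Let $\Omega\ne0$. There are $T,C>0$ and a smooth shear flow $u_*$ with the following property. For all small $\nu$ and all $L\in[0,\log^2\nu]$ there is a smooth solution $u^\nu$ of \eqref{eq:visc} such that
\begin{gather*}
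\|u^\nu(0)-u_*\|_{C^\alpha}\le C_\alpha\,\nu^{1/2-\alpha}e^{-L}\qquad(\alpha\ge0),\\
\|u^\nu(t)\|_{C^\alpha}\le C+C\nu^{1/2-\alpha}(1+L)^{1/2}\qquad(0\le\alpha\le1,\ 0\le t\le T),\\
D^\nu(t)\ge t/C-C\nu^{1/3}\qquad(0\le t\le T).
\end{gather*}
\end{prop}

The choices $L=0$ and $L=\log^2\nu$ give (a) and (b) in Theorem \ref{thm:visc}(ii).

\subsection{Construction of initial data}

Let $L^2_0$ be the space of complex functions in $L^2(0,\pi)$ with mean zero. For real $h\in H^1(0,\pi)$ and $\im c>0$ define
\[
A_hf=-i\Big(hf-h'\!\int_0^zf\Big)^{\sim},\qquad \mathcal D_h(c)=\int_0^\pi\frac{\de z}{(h-c)^2},
\]
where $(\cdot)^\sim$ again means that the vertical mean is removed. The operator $A_h$ is bounded on $L^2_0$. The equation $\mathcal D_h(c)=0$ is the classical dispersion relation for long waves on the shear flow $h$; it underlies the ill-posedness result of \cite{Ren}. For a simple zero $c$ of $\mathcal D_h$ we put
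\begin{gather*}
Z_h=\int_0^z\frac{\de z'}{(h-c)^2},\qquad f_h=\big((h-c)Z_h\big)',\qquad
\ell_h(f)=\frac1{\mathcal D_h'(c)}\int_0^\pi\frac{f\de z}{(h-c)^2},\\
\Pi_hf=\ell_h(f)f_h,\qquad
g(h)=\frac{\im c}2\,\im\frac{\int_0^\pi h'\,\big(|Z_h|^2(h-c)^{-3}\big)'\de z}{\int_0^\pi(h-c)^{-3}\de z}.
\end{gather*}

\begin{lem}\label{lem:shear}
Let $h_*(z)=\tanh(n\cos z)$ with $n$ large. On a neighbourhood $\cN$ of $h_*$ in $H^1(0,\pi)$ there is a smooth branch $c=c(h)$ of simple zeros of $\mathcal D_h$ with the following properties.
\begin{enumerate}
\item[(i)] $\gamma_*:=\im c(h_*)\in(0.9,1.1)$ and $g(h_*)>0$.
\item[(ii)] $A_hf_h=-icf_h$, $\ \ell_hA_h=-ic\,\ell_h$ and $\ell_h(f_h)=1$.
\item[(iii)] There are two equivalent inner products on $L^2_0$ such that, for $h\in\cN$,
\[
\re\big(A_h(1-\Pi_h)f,f\big)_1\le0.4\,(f,f)_1,\qquad\re(A_hf,f)_2\le1.3\,(f,f)_2 .
\]
\item[(iv)] $c'(h)[\varphi]=\int\varphi\,(h-c)^{-3}\big/\int(h-c)^{-3}$. In particular $c'(h)[h]=c(h)$.
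\end{enumerate}
\end{lem}

\begin{proof}
As $n\to\infty$, $h_*\to\sgn\cos z$ boundedly. Hence $\mathcal D_{h_*}(c)\to\pi(1+c^2)/(1-c^2)^2$ locally uniformly in $\{\im c>0\}$. There are no zeros with $|c|\ge2$, since there $\re(1-h_*/c)^{-2}>0$. By Hurwitz's theorem, for large $n$ there is exactly one zero in $\{\im c\ge1/4\}$. It is simple, and it tends to $i$. The implicit function theorem gives the branch $c(h)$ and (iv).

We now compute $g(h_*)$. As $n\to\infty$,
\[
\int_0^\pi(h_*-c)^{-3}\de z\to\frac\pi2\big((1-i)^{-3}+(-1-i)^{-3}\big)=\frac{i\pi}4 .
\]
The functions $Z=Z_{h_*}$ are uniformly Lipschitz, and $Z(\pi/2)\to i\pi/4$. On $(0,\pi)$ we have $h_*'=-n\sin z\,(1-h_*^2)$ and $\int|h_*'|\le2$. With the substitution $s=h_*(z)$, the numerator in $g$ becomes
\begin{align*}
-3\int_0^\pi\frac{|Z|^2\,(h_*')^2}{(h_*-c)^4}\de z+O(1)
&=-3n\Big(\frac{\pi^2}{16}\int_{-1}^1\frac{1-s^2}{(s-i)^4}\de s+o(1)\Big)\\
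&=-n\Big(\frac{\pi^2}{16}+o(1)\Big),
\end{align*}
because the last integral equals $1/3$. Thus $g(h_*)=n(\pi/8+o(1))$. This proves (i), and we fix $n$.

Let $f=F'$ with $F(0)=F(\pi)=0$, and let $\im c>0$. The equation $(iA_h-c)f=\varphi$, with $\varphi\in L^2_0$, says that $(h-c)F'-h'F=\varphi+C_0$ for a constant $C_0$. Equivalently,
\begin{equation}\label{eq:resolv}
F=(h-c)\int_0^z\frac{\varphi+C_0}{(h-c)^2}\de z',\qquad\int_0^\pi\frac{\varphi\de z}{(h-c)^2}+C_0\mathcal D_h(c)=0 .
\end{equation}
If $\mathcal D_h(c)\ne0$, then $iA_h-c$ is invertible. For $c=c(h)$, its kernel is spanned by $f_h$ and its range is $\ker\ell_h$. An integration by parts gives $\int f_h(h-c)^{-2}=2\int(h-c)^{-3}=\mathcal D_h'(c)$. This proves (ii). It also shows that $iA_h-c(h)$ is invertible on $\ker\ell_h$.

Consequently, the spectrum of $A_{h_*}(1-\Pi_{h_*})$ lies in $\{\re<0.3\}$ and that of $A_{h_*}$ lies in $\{\re<1.2\}$. If a bounded operator $A$ has its spectrum in $\{\re<\theta\}$, then $\int_0^\infty e^{-2\theta s}\|e^{sA}f\|^2\de s$ defines an equivalent inner product for which $\re(Af,f)\le\theta(f,f)$. Since $A_h$ and $\Pi_h$ are norm continuous in $h$, (iii) follows after shrinking $\cN$.
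\end{proof}

We now set
\[
u_*=(h_*,\,\sgn(\Omega)h_*),\qquad\lambda=\lfloor\gamma_*/\nu\rfloor,\qquad\eps=1/\lambda,\qquad\gamma=\nu\lambda=\gamma_*+O(\eps).
\]
For small $\nu$ we have $\gamma\in(0.9,1.1)$. Let $u^\nu$ be the solution of \eqref{eq:visc} with
\[
u^\nu(0)=u_*(z)+\eps^{1/2}e^{-L}\re\big(f_{h_*}(z)e^{i\lambda x_1}\big)\,e_1 .
\]
Since $Z_{h_*}(\pi)=0$, the function $f_{h_*}$ is smooth, even, $2\pi$-periodic and has mean zero. So the datum is admissible, and it satisfies the first estimate of Proposition \ref{prop:anom}.

\subsection{Reformulation in fast variables}

By uniqueness, $u^\nu(t,x,z)=v(\lambda t,\lambda x_1,z)$, where $v(s,\xi,z)$ is smooth and $2\pi$-periodic in $\xi$ and $z$. With $W=-\int_0^z\partial_\xi v_1\de z'$ it solves
\begin{equation}\label{eq:v}
\partial_sv+v_1\partial_\xi v+W\partial_zv+(\partial_\xi p)e_1+\eps\Omega v^\perp=\gamma\partial_\xi^2v+\gamma\eps^2\partial_z^2v .
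\end{equation}
In the rest of this section, $\langle\cdot\rangle$ is the mean in $\xi$, and Sobolev norms are taken in $(\xi,z)$ at a fixed time. Write $V=\langle v\rangle$ and $y=v-V$. Then $\overline{y_1}=0$ and
\begin{equation}\label{eq:V}
\partial_sV=-\partial_z\langle Wy\rangle-\eps\Omega V^\perp+\gamma\eps^2\partial_z^2V .
\end{equation}
Let $\phi_k\in L^2_0$, $k\ge1$, be the Fourier coefficients of $y_1$ in $\xi$. They satisfy
\begin{equation}\label{eq:modes}
\partial_s\phi_k=(kA_{V_1}-\gamma k^2)\phi_k+N_k ,
\end{equation}
where $N_k$ are the Fourier coefficients of
\[
N=\big(-\partial_\xi(y_1^2)-\partial_z(Wy_1)+\eps\Omega y_2+\gamma\eps^2\partial_z^2y_1\big)^\sim .
\]
As long as $V_1\in\cN$, we define the amplitude $a$, the main wave $q$ and the remainder $r$ by
\[
a=2\ell_{V_1}(\phi_1),\qquad q=\re\big(af_{V_1}e^{i\xi}\big),\qquad r=y_1-q .
\]
We also define the growth rate $\mu$ and two coefficients:
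\[
\mu=\im c(V_1)-\gamma,\qquad b=\Omega\,\im c'(V_1)[V_2],\qquad g=g(V_1).
\]
At $s=0$ we have $a=\eps^{1/2}e^{-L}$, $r=0$, $y_2=0$, $\mu=O(\eps)$ and $b=|\Omega|\gamma_*>0$.

The quantities $c$, $f_{V_1}\in L^2_0$, $\ell_{V_1}$, $b$ and $g$ are smooth functions of $V\in H^1$. Fix $\delta>0$ so small that on the ball $\|V-u_*\|_{H^1}\le\delta$ they are bounded together with their first derivatives, $V_1\in\cN$, and $b$, $g$ and $\im c$ have positive lower bounds.

\subsection{Proof of Proposition \ref{prop:anom}}

Let $T\le1$. Suppose that on an interval $[0,s_*]\subset[0,T/\eps]$ we have
\begin{equation}\label{eq:boot}
\begin{gathered}
\|v\|_{H^4}\le\|u_*\|_{H^4}+1,\qquad\|V-u_*\|_{H^1}\le\delta,\qquad\|r\|_{L^2}\le|a|,\\
0<|a|\le\eps^{1/3},\qquad|\mu|\le\eps^{1/3},\qquad\big|(\log|a|)'\big|\le\tfrac18 .
\end{gathered}
\end{equation}
We will show that all these inequalities are strict if $T$, and then $\eps$, are small enough. The constants below depend only on $u_*$ and $\Omega$. In Gronwall's lemma we use that $|a(s')|\le e^{(s-s')/8}|a(s)|$ for $s'\le s$.

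\medskip\noindent\emph{Step 1: the amplitude controls the fluctuation.}
By \eqref{eq:boot}, $\|y_1\|_{L^2}\lesssim|a|$. Estimate \eqref{eq:s3} of Lemma \ref{lem:sob} then gives $\|y_2\|_{L^2}\lesssim|a|$. Next, \eqref{eq:s2} and \eqref{eq:V} give
\begin{equation}\label{eq:yV}
\|y\|_{H^3}\lesssim|a|,\qquad\|\partial_sV\|_{H^1}\lesssim|a|^2+\eps,\qquad\|N\|_{L^2}\lesssim|a|(|a|+\eps).
\end{equation}
The Fourier coefficients of $r$ are $r_k=\phi_k$ for $k\ge2$ and $r_1=(1-\Pi_{V_1})\phi_1$. The last one solves
\[
\partial_sr_1=\big(A_{V_1}(1-\Pi_{V_1})-\gamma\big)r_1+(1-\Pi_{V_1})N_1-(\partial_s\Pi_{V_1})\phi_1 .
\]
Let $X=(r_1,r_1)_1+\sum_{k\ge2}(r_k,r_k)_2$, which is comparable to $\|r\|_{L^2}^2$. We have $0.4-\gamma\le-\frac12$, and $1.3k-\gamma k^2\le-\frac12$ for $k\ge2$. By Lemma \ref{lem:shear}(iii) and \eqref{eq:yV},
\[
X'\le-X+CX^{1/2}|a|(|a|+\eps)\le-\tfrac34X+C|a|^2(|a|^2+\eps^2).
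\]
Since $X(0)=0$, we conclude that
\begin{equation}\label{eq:r}
\|r\|_{L^2}\lesssim|a|(|a|+\eps).
\end{equation}

\medskip\noindent\emph{Step 2: equations for $a$ and $\mu$.}
We claim that
\begin{equation}\label{eq:ode}
(\log|a|)'=\mu+O(|a|^2+\eps),\qquad\mu'=\eps b-g|a|^2+O(|a|^3+\eps^2).
\end{equation}
For a weight $\varphi(\xi,z)$ bounded in $C^2$, consider the bilinear form
\[
B_\varphi(f_1,f_2)=\int_\T\int_0^\pi\Big(f_1f_2\,\partial_\xi\varphi-\Big(\int_0^z\partial_\xi f_1\Big)f_2\,\partial_z\varphi\Big)\de z\de\xi .
\]
Then $B_\varphi(y_1,y_1)$ is the pairing of $-\partial_\xi(y_1^2)-\partial_z(Wy_1)$ with $\varphi$. The derivative on $f_1$ can be moved by parts. Hence, by \eqref{eq:yV} and \eqref{eq:r},
\begin{equation}\label{eq:B}
B_\varphi(y_1,y_1)-B_\varphi(q,q)=B_\varphi(y_1,r)+B_\varphi(r,q)=O\big(|a|^2(|a|+\eps)\big).
\end{equation}

By \eqref{eq:modes} and Lemma \ref{lem:shear}(ii),
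\[
a'=(-ic-\gamma)a+2\ell_{V_1}(N_1)+2(\partial_s\ell_{V_1})\phi_1 .
\]
The formula for $\ell_{V_1}$ annihilates constants. So the quadratic part of $\ell_{V_1}(N_1)$ is a bounded multiple of $B_\varphi(y_1,y_1)$ with $\varphi=e^{-i\xi}(V_1-c)^{-2}$. For this weight $B_\varphi(q,q)=0$, since products of two first harmonics contain no first harmonic. The other terms are $O(|a|(|a|^2+\eps))$ by \eqref{eq:yV}. This proves the first equation in \eqref{eq:ode}.

Next, $\mu'=\im c'(V_1)[\partial_sV_1]$. In \eqref{eq:V}, the Coriolis term contributes $\eps b$ and the viscous term contributes $O(\eps^2)$. By \eqref{eq:B} with $\varphi=(V_1-c)^{-3}$, we may replace $y_1$ by $q$ in the flux term, at the cost of $O(|a|^3+\eps|a|^2)=O(|a|^3+\eps^2)$. Let $F=(V_1-c)Z_{V_1}$, so that $\partial_zF=f_{V_1}$ and $\partial_z^2F=Z_{V_1}\partial_z^2V_1$. The vertical velocity of $q$ is $W_q=\re(-iaFe^{i\xi})$. With $F^*$ the complex conjugate of $F$,
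\[
-\partial_z\langle W_q\,q\rangle=-\frac{|a|^2}2\,\partial_z\im\big(F\,\partial_zF^*\big)=|a|^2\,\frac{\im c}2\,|Z_{V_1}|^2\,\partial_z^2V_1 .
\]
We apply $\im c'(V_1)$ and integrate by parts, using $\partial_zV_1=0$ at $z=0,\pi$. The result is $-g|a|^2$. This proves \eqref{eq:ode}.

\medskip\noindent\emph{Step 3: the average intensity of the wave.}
Integrate the second equation in \eqref{eq:ode}. For small $\eps$ its error terms are absorbed by the two main terms. Since $|\mu|\le\eps^{1/3}$, we get
\begin{equation}\label{eq:avg}
\frac{\eps s}C-C\eps^{1/3}\le\int_0^s|a|^2\de s'\le C\eps s+C\eps^{1/3}.
\end{equation}
In particular, $\int_0^{s_*}(|a|^2+\eps)\de s\lesssim T+\eps^{1/3}$.

\medskip\noindent\emph{Step 4: an almost conserved quantity.}
Put
\[
I=\frac{g|a|^2}{\eps b},\qquad\cH=\frac{\mu^2}{\eps b}+I-\log I .
\]
Then $\cH\ge1$, $I\le2\cH$ and $|a|^2+\mu^2\lesssim\eps\cH$. By \eqref{eq:yV}, $|b'|+|g'|\lesssim|a|^2+\eps$. So \eqref{eq:ode} becomes
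\[
\mu'=\eps b\,(1-I)+O(|a|^3+\eps^2),\qquad(\log I)'=2\mu+O(|a|^2+\eps).
\]
In $\cH'$ the leading terms $2\mu(1-I)$ and $2\mu(I-1)$ cancel. What remains is
\[
|\cH'|\lesssim\frac{|\mu|}\eps\,(|a|^3+\eps^2)+\Big(\frac{\mu^2}\eps+I+1\Big)(|a|^2+\eps)\lesssim(|a|^2+\eps)\,\cH ,
\]
where we used $|\mu||a|\lesssim\eps\cH$. Since $\cH(0)\lesssim1+L$, Step 3 and Gronwall's lemma yield
\begin{equation}\label{eq:amp}
|a|^2+\mu^2\lesssim\eps\,(1+L).
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
By \eqref{eq:s1}, \eqref{eq:yV} and Step 3,
\[
\|v\|_{H^4}^2\le\|u_*\|_{H^4}^2+C(T+\eps^{1/3}),\qquad\|V-u_*\|_{H^1}\le C(T+\eps^{1/3}).
\]
We fix $T$ so small that, for small $\eps$, the first two inequalities in \eqref{eq:boot} are strict. Since $L\le\log^2\nu$, the others are strict for small $\eps$ by \eqref{eq:r}, \eqref{eq:ode} and \eqref{eq:amp}. The bound on $(\log|a|)'$ prevents $a$ from vanishing in finite time.

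At $s=0$, the estimates \eqref{eq:yV} and \eqref{eq:r} hold by the choice of the datum. Hence \eqref{eq:ode} holds there, and \eqref{eq:boot} is strict at $s=0$. By continuity, \eqref{eq:boot} holds on $[0,T/\eps]$.

Since $H^3(\T^2)\subset C^1(\T^2)$, we have $\|u^\nu(t)\|_{C^\alpha}\lesssim1+\lambda^\alpha|a(\lambda t)|$. So \eqref{eq:amp} gives the second estimate of the proposition. Finally, $|a|\lesssim\|\partial_\xi v\|_{L^2}$, and therefore
\[
D^\nu(t)\gtrsim\gamma\int_0^{t/\eps}\|\partial_\xi v\|_{L^2}^2\de s\gtrsim\int_0^{t/\eps}|a|^2\de s .
\]
The third estimate follows from \eqref{eq:avg}. \qed

\section{Appendix}\label{sec:app}

\subsection{Oscillating profiles}

\begin{lem}\label{lem:profile}
Let $F$ and $G$ be profiles and let $\lambda$ be a positive integer. Then
\begin{gather*}
\sum_k\big\|\widehat{F^\lambda}(k)\big\|_{L^1_{t,z}}\le C,\qquad\|F^\lambda-F_{(0)}\|_*\le\frac C\lambda,\\
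[F^\lambda,G^\lambda]\le\sum_n[F_{(n)},G_{(-n)}]+\frac C\lambda\le2C,
\end{gather*}
where $C$ depends only on $T$ and on the $C^5$ norms of $F$ and $G$.
\end{lem}

\begin{proof}
We have $F^\lambda=\sum_{n,k}\widehat{F_{(n)}}(k)\,e^{i(k+n\lambda e_1)\cdot x}$ and $\sum_{n,k}\langle k\rangle\|\widehat{F_{(n)}}(k)\|_{L^\infty}\lesssim\|F\|_{C^5}$. This gives the first estimate. For $n\ne0$ we have $\langle k+n\lambda e_1\rangle^{-1}\le\langle k\rangle/\lambda$, which gives the second. By the triangle inequality,
\[
[F^\lambda,G^\lambda]\le\sum_{n,n',k,l}\frac{\|\widehat{F_{(n)}}(k)\,\widehat{G_{(n')}}(l)\|_{L^1_{t,z}}}{\langle k+l+(n+n')\lambda e_1\rangle}.
\]
The terms with $n+n'=0$ add up to $\sum_n[F_{(n)},G_{(-n)}]$. In all other terms the weight is at most $\langle k\rangle\langle l\rangle/\lambda$.
\end{proof}

\subsection{Sobolev estimates}

\begin{lem}\label{lem:sob}
Let $v=V+y$ be a smooth solution of \eqref{eq:v} with $\gamma\in(0.9,1.1)$ and $\eps\le1$. As long as $\|v\|_{H^4}\le M$, we have
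\begin{align}
\tfrac{\mathrm d}{\mathrm ds}\|v\|_{H^4}^2&\le C\|y\|_{L^2}^2,\label{eq:s1}\\
\tfrac{\mathrm d}{\mathrm ds}\|y\|_{H^3}^2+\gamma\|y\|_{H^3}^2&\le C\|y\|_{L^2}^2,\label{eq:s2}\\
\tfrac{\mathrm d}{\mathrm ds}\|y_2\|_{L^2}^2+\gamma\|y_2\|_{L^2}^2&\le C\|y_1\|_{L^2}^2,\label{eq:s3}
\end{align}
where $C=C(M,\Omega)$.
\end{lem}

\begin{proof}
Put $Y_m=\|\partial_\xi v\|_{H^m}$. Then $\|y\|_{H^m}\le Y_m$ and $\|W\|_{H^m}\lesssim Y_m$. We use the product estimate on $\T^2$,
\begin{equation}\label{eq:prod}
\|\partial^\sigma f_1\,\partial^\tau f_2\|_{L^2}\lesssim\|f_1\|_{H^k}\|f_2\|_{H^k},\qquad|\sigma|+|\tau|\le k,\quad k\ge2 .
\end{equation}
By \eqref{eq:v} and \eqref{eq:V}, the fluctuation solves
\begin{equation}\label{eq:y}
\partial_sy+v_1\partial_\xi y+W\partial_zy+W\partial_zV+(\partial_\xi p)e_1+\eps\Omega y^\perp=\gamma\partial_\xi^2y+\gamma\eps^2\partial_z^2y+\partial_z\langle Wy\rangle .
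\end{equation}

We perform the $H^m$ energy estimate for $\varphi$, where $(\varphi,m)$ is $(v,4)$ or $(y,3)$. The pressure, the Coriolis term and the last term of \eqref{eq:y} do not contribute. The transport terms give integrals
\[
\int\partial^\sigma v_1\ \partial^{\beta-\sigma}\partial_\xi\varphi\cdot\partial^\beta\varphi
\qquad\text{and}\qquad
\int\partial^\sigma W\ \partial^{\beta-\sigma}\partial_z\varphi\cdot\partial^\beta\varphi,
\]
with $0\ne\sigma\le\beta$ and $|\beta|\le m$.

Consider an integral of the first kind, or one of the second kind in which $\sigma$ contains a $z$-derivative. As $\partial_zW=-\partial_\xi v_1$, one factor is a derivative of $\partial_\xi v$ of order at most $m-1$. By \eqref{eq:prod} with $k=m-1$, the integral is bounded by $CY_{m-1}$ times the $H^m$ norms of the two other functions involved. It vanishes if both of these are replaced by their means in $\xi$, because $\langle\partial_\xi v\rangle=0$. So it is a sum of terms in which at least one of them is replaced by $y$, and it is $O(Y_{m-1}Y_m)$.

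In the remaining integrals $\sigma$ contains a $\xi$-derivative, and so does $\beta$. Then $\|\partial^\beta\varphi\|_{L^2}\le Y_{m-1}$. By \eqref{eq:prod}, the product of the other two factors is bounded in $L^2$ by $C\|\partial_\xi W\|_{H^{m-1}}\|\partial_z\varphi\|_{H^{m-1}}\lesssim Y_m$.

For $\varphi=y$ there is also the term $\int\partial^\beta(W\partial_zV)\cdot\partial^\beta y$. If $\beta$ contains a $\xi$-derivative, its two factors are $O(Y_3)$ and $O(Y_2)$ in $L^2$. Otherwise they are $O(Y_2)$ and $O(Y_3)$, since $\|W\|_{L^2_\xi H^3_z}\lesssim Y_2$.

By interpolation, $Y_{m-1}\le\theta Y_m+C_\theta\|y\|_{L^2}$ for every $\theta>0$. Altogether,
\[
\tfrac{\mathrm d}{\mathrm ds}\|\varphi\|_{H^m}^2+2\gamma Y_m^2\le CY_{m-1}Y_m\le\gamma Y_m^2+C\|y\|_{L^2}^2 .
\]
This proves \eqref{eq:s1} and \eqref{eq:s2}.

For \eqref{eq:s3}, multiply the second component of \eqref{eq:y} by $y_2$. After an integration by parts in $\xi$, the term with $W\partial_zV_2$ is bounded by $C\|y_1\|_{L^2}\|\partial_\xi y_2\|_{L^2}$. The Coriolis term obeys the same bound. Young's inequality and $\|y_2\|_{L^2}\le\|\partial_\xi y_2\|_{L^2}$ finish the proof.
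\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{BP} J.~Bourgain and N.~Pavlovi\'c. Ill-posedness of the Navier--Stokes equations in a critical space in 3D. \emph{J. Funct. Anal.} 255, 2008.

\bibitem{BMT1} D.~W. Boutros, S.~Markfelder and E.~S. Titi. On energy conservation for the hydrostatic Euler equations: an Onsager conjecture. \emph{Calc. Var. Partial Differential Equations} 62:219, 2023.

\bibitem{BMT2} D.~W. Boutros, S.~Markfelder and E.~S. Titi. Nonuniqueness of generalised weak solutions to the primitive and Prandtl equations. \emph{J. Nonlinear Sci.} 34, 2024. arXiv:2305.14505.

\bibitem{BMT3} D.~W. Boutros, S.~Markfelder and E.~S. Titi. A generalized framework for $L^r$ convex integration and its application to geophysical models. arXiv:2606.12192, 2026.

\bibitem{BCCDS} E.~Bru\`e, M.~Colombo, G.~Crippa, C.~De Lellis and M.~Sorella. Onsager critical solutions of the forced Navier--Stokes equations. \emph{Commun. Pure Appl. Anal.} 23, 2024.

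\bibitem{CINT} C.~Cao, S.~Ibrahim, K.~Nakanishi and E.~S. Titi. Finite-time blowup for the inviscid primitive equations of oceanic and atmospheric dynamics. \emph{Comm. Math. Phys.} 337, 2015.

\bibitem{CT} C.~Cao and E.~S. Titi. Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics. \emph{Ann. of Math.} 166, 2007.

\bibitem{CCFS} A.~Cheskidov, P.~Constantin, S.~Friedlander and R.~Shvydkoy. Energy conservation and Onsager's conjecture for the Euler equations. \emph{Nonlinearity} 21, 2008.

\bibitem{CM} E.~Chiodaroli and M.~Mich\'alek. Existence and non-uniqueness of global weak solutions to inviscid primitive and Boussinesq equations. \emph{Comm. Math. Phys.} 353, 2017. arXiv:1609.02444.

\bibitem{Chr} M.~Christ. Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation. arXiv:math/0503366, 2005.

\bibitem{CET} P.~Constantin, W.~E and E.~S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165, 1994.

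\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi, Jr. The Euler equations as a differential inclusion. \emph{Ann. of Math.} 170, 2009.

\bibitem{DR} J.~Duchon and R.~Robert. Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations. \emph{Nonlinearity} 13, 2000.

\bibitem{Gis} N.~Gismondi. Nontrivial integrable weak stationary solutions to active scalar equations with non-odd drift. arXiv:2601.14592, 2026.

\bibitem{Ise} P.~Isett. A proof of Onsager's conjecture. \emph{Ann. of Math.} 188, 2018.

\bibitem{Kato} T.~Kato. On classical solutions of the two-dimensional non-stationary Euler equation. \emph{Arch. Rational Mech. Anal.} 25, 1967.

\bibitem{LR} P.~G. Lemari\'e-Rieusset. Highly singular (frequentially sparse) steady solutions for the 2D Navier--Stokes equations on the torus. \emph{J. Funct. Anal.} 288, 2025.

\bibitem{LTW} J.-L. Lions, R.~Temam and S.~Wang. On the equations of the large-scale ocean. \emph{Nonlinearity} 5, 1992.

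\bibitem{MC} G.~Michel and G.~P. Chini. Multiple scales analysis of slow--fast quasilinear systems. \emph{Proc. R. Soc. A} 475, 2019. arXiv:1903.05374.

\bibitem{NTWZ} \v S.~Ne\v casov\'a, T.~Tang, E.~Wiedemann and L.~Zhu. Energy conservation and vanishing viscosity limit for the primitive equations. arXiv:2505.15658, 2025.

\bibitem{Ons} L.~Onsager. Statistical hydrodynamics. \emph{Nuovo Cimento} 6 (Suppl.~2), 1949.

\bibitem{Pet} M.~Petcu. On the three-dimensional primitive equations. \emph{Adv. Differential Equations} 11, 2006.

\bibitem{Ren} M.~Renardy. Ill-posedness of the hydrostatic Euler and Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 194, 2009.

\end{thebibliography}
}

\end{document}
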